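# Renormalized determinants in a quantized gauge field: construction of three-dimensional quantum electrodynamics.

Claude

*Autonomous unpublished manuscript*

**Abstract.** On the three-dimensional torus, we integrate the zeta regularized determinant of the Dirac operator against the Maxwell measure and remove the ultraviolet cutoff. This constructs Euclidean quantum electrodynamics in dimension three, in finite volume, for every charge, every fermion mass including zero, and any number of four-component fermions. The gauge field measure and all fermionic Schwinger functions converge. The limit does not depend on the mollifier, and only the vacuum energy is renormalized.

The limit measure is singular with respect to the Maxwell measure and equivalent to an explicit Gaussian measure. For massive fermions it is not Gaussian. The proof rests on a decomposition of $-\log\det_\zeta$ into nonnegative, strictly local, gauge invariant terms.

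## 1. Introduction.

Let $\mathbb T=(\mathbb R/\mathbb Z)^3$ and let $\sigma=(\sigma_1,\sigma_2,\sigma_3)$ be the Pauli matrices. For a real $1$-form $A$, let $D_A=\sigma\cdot(-i\nabla+A)$ act on $L^2(\mathbb T;\mathbb C^2)$. This paper gives a meaning to the probability measure

$$Z^{-1}\det(D_A^2+m^2)^N\exp\Big(-\frac1{2e^2}\int_{\mathbb T}|\operatorname{curl}A|^2\Big)[dA].\tag{1.1}$$

It is what remains of quantum electrodynamics after integrating out $N$ four-component Dirac fields of charge $e>0$ and mass $m\ge0$. Since $e$ and $m$ are arbitrary, scaling covers cubic tori of any size.

**1.0.1. From external to quantized potentials.** Dang [D] studies the determinant of a Dirac operator as a function of a smooth external potential. He shows that it is entire, and that its local renormalizations differ by exponentials of local polynomials, as Quillen had conjectured.

In field theory the determinant is an intermediate object. The potential is itself a quantum field, and the determinant has to be integrated. The estimates of [D] do not allow this. In dimension three they give the bound $C\exp(K\|A\|_{C^2}^4)$, which has no Gaussian integral, and a typical $A$ is a distribution of regularity just below $-\frac12$.

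**1.0.2. Functional determinants in constructive field theory.** In dimension two, the integration was carried out by Seiler [S] for the Yukawa model and by Weingarten–Challifour [WC] for electrodynamics. In dimension three the vacuum energy diverges like a power of the cutoff. Nelson's argument, which compares a global lower bound on the interaction with the probability of a large field, then fails.

The strongest result we know for (1.1) is Dimock's ultraviolet stability theorem [Di]. At weak coupling, it bounds the lattice partition function uniformly in the lattice spacing. It does not produce a limit, and to our knowledge the existence of the measure was open.

**1.0.3. The idea.** We write $-\log\det_\zeta$ as an integral over points $x$ and length scales $t$ of a density $\rho_t(x;A)$. This density is nonnegative, even in $A$, and depends only on $\operatorname{curl}A$ within distance $2t$ of $x$.

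Positivity controls large fields, one cube at a time. At scale $t$ the effective charge is $et^{1/2}$. Once the quadratic part of $\rho_t$ is absorbed in the Gaussian measure, evenness leaves a remainder of size $t^2$ per cube. There are $t^{-3}$ almost independent cubes, so the total remainder fluctuates by about $t^{-3/2}t^2=t^{1/2}$. This is summable over dyadic scales.

### 1.1. Notations.

The positive constants $c,C$ may depend on $e,m,N$ and the mollifier, but not on the cutoff or the scale. Fourier modes $k$ range over $2\pi\mathbb Z^3\setminus\{0\}$.

A *scale* is a number $\ell=2^{-j}$ with $j\in\mathbb N$. For $L=1/\ell$, the potential $A^\ell(y)=\ell A(\ell y)$ lives on $\mathbb T_L=(\mathbb R/L\mathbb Z)^3$, and $D_{A^\ell}$ is unitarily equivalent to $\ell D_A$.

We write $\Delta_i$ for the Littlewood–Paley blocks, $B_p^s$ for the Besov space $B^s_{p,\infty}$, and $\mathcal C^s$ for the closure of the smooth functions in $B^s_{\infty,\infty}$.

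## 2. Preliminary material.

### 2.1. Gaussian measures on potentials.

Up to gauge, a potential is $A=a+W$, where $a\in[-\pi,\pi]^3$ is constant and $W$ is divergence free with mean zero. Let $\mathcal A$ be the space of such pairs with $W\in\mathcal C^{-3/5}$. Let $\xi$ be white noise projected onto divergence free fields of mean zero.

For an even weight $w(k)\ge k^2/e^2$, let $\mu_w$ be the law of $(a,w^{-1/2}\xi)$, with $a$ uniform and independent of $\xi$. Its formal density is $\exp(-\frac12\sum_k w(k)|\hat W(k)|^2)$. By Kakutani's theorem, $\mu_w$ and $\mu_{w'}$ are equivalent if $\sum_k(w/w'-1)^2<\infty$, and mutually singular otherwise.

The **Maxwell measure** $\mu$ has weight $k^2/e^2$. We denote by $\mu_*$ the measure with weight

$$w_*(k)=\frac{k^2}{e^2}+\frac N8|k| .$$

**Lemma 2.1 (Gaussian Hölder inequality, [CDP, Theorem 1]).** *Let $\mathcal H_1,\dots,\mathcal H_n$ be closed subspaces of a separable centered Gaussian space. Suppose that $\operatorname{Var}(\sum h_i)\le C_0\sum\operatorname{Var}(h_i)$ whenever $h_i\in\mathcal H_i$. If $F_i\ge0$ is measurable with respect to $\mathcal H_i$, then*

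$$\mathbb E\prod_iF_i\le\prod_i\big(\mathbb EF_i^{C_0}\big)^{1/C_0}.$$

The reference treats finite dimensional $\mathcal H_i$. The general case follows by conditioning on finite dimensional subspaces and using Fatou's lemma.

### 2.2. Paraproducts.

For a matrix valued $P$, write $Pu=P\prec u+P\circ u+P\succ u$. The three terms are the sums of $\Delta_iP\,\Delta_ju$ over $i<j-1$, $|i-j|\le1$ and $i>j+1$ respectively. The following maps are bounded [BCD, Ch. 2], [GIP], [MW, App. A]:

- $\succ\ :\mathcal C^s\times L^p\to B_p^s$, for all $s$;
- $\prec\ :\mathcal C^s\times B_p^{s'}\to B_p^{s+s'}$, for $s<0$;
- $\circ:\mathcal C^s\times B_p^{s'}\to B_p^{s+s'}$, for $s+s'>0$;
- $\operatorname{Com}(V,U,u)=V\circ(U\succ u)-(V\circ U)u$, from $\mathcal C^{-3/5}\times\mathcal C^{2/5}\times B_p^{2/5}$ to $B_p^{-1/5}$.

The proofs use only the inequalities of Bernstein, Young and Hölder. The constants on $\mathbb T_L$ are therefore uniform in $L\ge1$.

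### 2.3. The regularized theory.

Fix a smooth $\vartheta\ge0$ of integral one, supported in the unit ball. Put $\vartheta_\varepsilon=\varepsilon^{-3}\vartheta(\cdot/\varepsilon)$ and $A_\varepsilon=a+\vartheta_\varepsilon*W$. Define

$$d\nu_\varepsilon=Z_\varepsilon^{-1}\det{}_\zeta(D_{A_\varepsilon}^2+m^2)^N\,d\mu ,$$

where the zeta determinant is zero if the operator has a kernel. This regularization is gauge invariant. The proof will show that $0<Z_\varepsilon<\infty$ for small $\varepsilon$.

Let $\mathbf D_A$ be the direct sum of $N$ copies of $(iD_A+m)\oplus(iD_A-m)$. Given a function $\Psi$ on $\mathcal A$ and $\varphi_i,\psi_i\in L^2(\mathbb T;\mathbb C^{4N})$, the rules of Berezin integration give the **Schwinger functions**

$$S_\varepsilon=\int\Psi(a,W)\,\det\big(\langle\varphi_i,\mathbf D_{A_\varepsilon}^{-1}\psi_j\rangle\big)_{i,j\le n}\,d\nu_\varepsilon .\tag{2.1}$$

## 3. Main Theorems.

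### 3.1. Removal of the cutoff.

**Theorem 1.** *Let $e>0$, $m\ge0$ and $N\ge1$.*

1. *As $\varepsilon\to0$, $\nu_\varepsilon$ converges weakly on $\mathcal A$ to a probability measure $\nu$, which does not depend on $\vartheta$.*
2. *Under $\nu$, the operators $D_{A_\varepsilon}$ converge in probability, in the norm resolvent sense, to a self-adjoint operator $D_A$. It has compact resolvent and is almost surely invertible.*
3. *If $\Psi$ is continuous and $|\Psi|\le Ce^{C\|W\|_{\mathcal C^{-3/5}}}$, then $S_\varepsilon$ converges to (2.1) written with $\nu$ and $D_A$. For bounded $\Psi$, the limit is at most $C^{n+1}\sup|\Psi|\prod_i\|\varphi_i\|\|\psi_i\|$ in modulus.*

### 3.2. Structure of the limit.

**Theorem 2.** *The measure $\nu$ is equivalent to $\mu_*$ and singular with respect to $\mu$. If $m>0$, the law of $W$ under $\nu$, and hence that of the field strength, is not Gaussian.*

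Theorem 1 also gives the interacting counterpart of the entire functions of [D]. Put $\langle u,v\rangle_e=e^{-2}\int\operatorname{curl}u\cdot\operatorname{curl}v$.

**Corollary 3.1.** *For $h$ smooth, divergence free and of mean zero, let $Z_\varepsilon(h)$ be the partition function with $A_\varepsilon$ replaced by $A_\varepsilon+\vartheta_\varepsilon*h$. Then*

$$\frac{Z_\varepsilon(h)}{Z_\varepsilon}=\int e^{\langle W,h\rangle_e-\frac12\langle h,h\rangle_e}\,d\nu_\varepsilon\ \longrightarrow\ \int e^{\langle W,h\rangle_e-\frac12\langle h,h\rangle_e}\,d\nu .\tag{3.1}$$

*The limit, which generates the correlation functions of the current, is an entire function of $h$ bounded by $Ce^{C\|h\|_{H^1}^2}$.*

### Relation with other works.

For the three-dimensional abelian Higgs model, Balaban [B] proved ultraviolet stability and King [K] constructed the continuum limit. Magnen–Sénéor [MS] studied the three-dimensional Yukawa model. The recent constructions [BCCKM, BCHZ] concern gauge fields coupled to scalar matter in dimension two. The singularity in Theorem 2 resembles that of the $\Phi^4_3$ measure [BG]. The term $N|k|/8$ is the classical one-loop vacuum polarization [AP].

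Our tools are known. Localization by finite propagation speed goes back to [CGT], and Bauerschmidt [Ba] used it to decompose covariances. The resolvent of a rough operator is built by paracontrolled calculus, following [GIP, AC]. Lemma 2.1 plays the role of the checkerboard estimates of constructive field theory. The new point is their combination with the positivity of $\rho_t$, which replaces the renormalization group analysis of large field regions.

We work on the trivial $U(1)$ bundle. We do not treat the infinite volume limit, reflection positivity, or the convergence of lattice approximations.

## 4. A local factorization of the zeta determinant.

**Plan of the proof.** This section is deterministic, and all potentials in it are smooth. We define $\rho_t$, estimate it in a norm that stays finite for typical fields, and factorize $\det_\zeta$. Section 5 proves Theorem 1 by estimating each scale separately. Section 6 proves Theorem 2. Two lemmas of standard type are proved in the appendix.

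### 4.1. The local densities.

Set

$$\chi(\omega)=c\int_{|\omega|}^\infty u^{-99}\sin^{100}(u/100)\,du,\qquad\chi(0)=1 .$$

This function is decreasing on $[0,\infty)$ and comparable to $(1+|\omega|)^{-98}$. It extends to an even entire function of exponential type $1$, which is $O(|\omega|^{-98})$ in horizontal strips. Write $\chi(\omega)=\Phi(\omega^2)$ and define

$$\rho_t(x;A)=\operatorname{tr}\Phi\big(t^2(D_A^2+m^2)\big)(x,x),\qquad\Theta_t(A)=\int_{\mathbb T}\rho_t(x;A)\,dx .$$

**Lemma 4.1.** *We have $\rho_t(x;A)=\rho_t(x;-A)\ge0$. For $t\le\frac1{32}$, $\rho_t(x;A)$ depends only on $\operatorname{curl}A$ in the ball $B(x,2t)$, and is unchanged if computed on a covering torus.*

*Proof.* Positivity follows from $\chi\ge0$. The antiunitary map $u\mapsto\sigma_2\bar u$ conjugates $D_A$ to $D_{-A}$, which gives evenness. This is Furry's theorem.

The function $f(\lambda)=\Phi(t^2(\lambda^2+m^2))$ has exponential type $t$, so $\hat f$ is supported in $[-t,t]$. Since $e^{isD_A}$ propagates at unit speed, the kernel of $f(D_A)$ near $(x,x)$ only involves $A$ in a ball of radius slightly larger than $t$. Two potentials with the same curl on $B(x,2t)$ are gauge equivalent there, and gauge transformations preserve the diagonal of the kernel. ∎

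We separate the quadratic part from the remainder:

$$\rho_t^{(2)}(x;A)=\tfrac12\partial_g^2\rho_t(x;gA)\big|_{g=0},\qquad r_t(x;A)=\rho_t(x;A)-\rho_t(x;0)-\rho_t^{(2)}(x;A).$$

Both have the locality property of Lemma 4.1.

### 4.2. Resolvent bounds for rough potentials.

On $\mathbb T_L$, let $G=(D_0-i)^{-1}$. The *pair* of a potential $A$ is $(V,\mathbb V)=(\sigma\cdot A,\,-V\circ GV)$. Its *size* is

$$K(A)=\|V\|_{\mathcal C^{-3/5}}+\|\mathbb V\|_{\mathcal C^{-1/5}}^{1/2}.$$

Clearly $K(gA)=|g|K(A)$. By §2.2 we also have $K(A+v)\le C(K(A)+\|v\|_\infty)$. For $A$ on $\mathbb T$ we put $K_\ell(A)=K(A^\ell)$.

**Lemma 4.2.** *There is $\delta_0>0$, independent of $L\geq1$, with the following property. To every complex pair $(V,\mathbb V)\in\mathcal C^{-3/5}\times\mathcal C^{-1/5}$ of size less than $\delta_0$ one can associate an injective operator $R$ on $L^2$. The maps $R\in\mathcal B(L^2)$ and $R^4\in\mathcal B(L^2,C^0)$ are holomorphic and bounded uniformly in $L$. For the pair of a smooth real $A$, we have $R=(D_A-i)^{-1}$.*

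The proof is in §7.1.

### 4.3. Estimates on the densities.

**Proposition 4.3.** *There is $\delta>0$ such that the following holds. Let $\ell\le\frac1{32}$ be a scale, $t\in(\ell/2,\ell]$, and let $A,h$ be smooth. Put $b=\ell^2\|\nabla h\|_\infty$ and $\kappa=K_\ell(A)+b$. Then*

$$|\rho^{(2)}_t(x;A+h)|\le C\ell^{-3}\kappa^2,\qquad r_t(x;A+h)\ge-C\ell^{-3}\kappa^2.\tag{4.1}$$

*If $\kappa\le\delta$, then $\rho_t(x;A+h)\le C\ell^{-3}$ and*

$$|r_t(x;A+h)|\le C\ell^{-3}\kappa^4,\qquad|r_t(x;A+h)-r_t(x;A)|\le C\ell^{-3}\kappa^3b.\tag{4.2}$$

*Finally, $\rho_t^{(2)}(x;A)$ extends to a continuous function of the pair of $A^\ell$, uniformly in $x$ and $t$.*

*Proof.* By Lemma 4.1 we may replace $h$ by $\eta\,(h-h(x))$, where $0\le\eta\le1$ equals $1$ on $B(x,2\ell)$ and is supported in $B(x,3\ell)$. After rescaling, this becomes a potential $v$ on $\mathbb T_L$ with $\|v\|_\infty\le Cb$. Consider the family

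$$A(g,\tau)=\frac g\kappa\Big(A^\ell+\tau\frac\kappa b\,v\Big),$$

omitting the last term if $b=0$. Its pair is polynomial in $(g,\tau)$, and has size at most $C|g|$ for complex $|\tau|\le2$. By Lemma 4.2 and Cauchy's estimates, $R$ and $R^4$ have bounded derivatives of each order on $|g|\le\delta$, $|\tau|\le1$, for a small constant $\delta$.

Now let $g,\tau$ be real and $D=D_{A(g,\tau)}$. Put $f(\lambda)=\Phi((t/\ell)^2\lambda^2+t^2m^2)$ and $F(\lambda)=(1+\lambda^2)^4f(\lambda)$. Then

$$f(D)=R^4F(D)R^{*4},\qquad F(D)=\frac1{2\pi i}\oint_{|\operatorname{Im}z|=1}F(z)(z-D)^{-1}dz,$$

$$(D-z)^{-1}=R\,\big(1-(z-i)R\big)^{-1}.$$

The last inverse equals $(D-i)(D-z)^{-1}$, so its norm on the contour is at most $1+|z-i|$. Hence the $n$-th derivatives of $(D-z)^{-1}$ in $(g,\tau)$ are $O(|z|^{2n+1})$, whereas $F(z)=O(|z|^{-90})$.

It follows that $\varrho(g,\tau)=\operatorname{tr}f(D)(x/\ell,x/\ell)$ has bounded derivatives up to order five. It is even in $g$, and

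$$\ell^3\rho_t(x;g(A+h))=\varrho(g\kappa,b/\kappa),\qquad\ell^3\rho_t(x;gA)=\varrho(g\kappa,0).$$

Two derivatives at $g=0$ give the first bound in (4.1), for any $\kappa$. The same formulas express $\rho^{(2)}_t$ through the Taylor coefficients of $R$ and $R^4$, which are continuous in the pair.

Suppose $\kappa\le\delta$. By evenness, the remainder of the second order expansion of $\varrho$ in $g$ is $O(g^4)$, and so is its $\tau$-derivative. This gives (4.2), and with it the second bound in (4.1).

If $\kappa>\delta$, that bound follows from $\rho_t\ge0$ and $\rho_t(x;0)\le C\ell^{-3}\le C'\ell^{-3}\kappa^2$. ∎

### 4.4. The factorization formula.

Let $\omega_n$ be the eigenvalues of $(D_A^2+m^2)^{1/2}$. Put $H(\omega)=\exp(-2\int_\omega^\infty\chi(u)\,du/u)$ and

$$I_\ell(A)=\exp\Big(-2\int_\ell^\infty\Theta_t(A)\frac{dt}t\Big)=\prod_nH(\ell\omega_n).$$

The function $H$ is continuous and positive except at $0$. It satisfies $H(\omega)\le\min(1,C\omega^2)$ and $1-H(\omega)=O(\omega^{-98})$. In particular $0\le I_\ell\le1$.

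**Proposition 4.4.** *For every scale $\ell\le\frac1{32}$ there is $c_\ell>0$ such that, for all smooth divergence free $A$,*

$$\det{}_\zeta(D_A^2+m^2)=c_\ell\,I_\ell(A)\exp\Big(-\frac12\sum_k\Pi_\ell(k)|\hat A(k)|^2-2\int_0^\ell\!\!\int_{\mathbb T}r_t(x;A)\,dx\,\frac{dt}t\Big).\tag{4.3}$$

*Here $\Pi_\ell$ is even and satisfies*

$$0\le\Pi_\ell(k)\le\min\big(|k|/8,\ C\ell k^2\big),\qquad|k|/8-\Pi_\ell(k)\le C/\ell.\tag{4.4}$$

*Proof.* If $D_A^2+m^2$ has a kernel, both sides vanish. Otherwise compare $A$ with the constant potential $A_0=(\pi,\pi,\pi)$, for which $D_{A_0}$ is invertible. Let $\zeta_A(s)=\operatorname{Tr}(D_A^2+m^2)^{-s}$. For $3<\operatorname{Re}s<98$,

$$\Big(\int_0^\infty t^{s-1}\chi(t)\,dt\Big)(\zeta_A-\zeta_{A_0})(s/2)=\int_0^\infty t^{s-1}\big(\Theta_t(A)-\Theta_t(A_0)\big)dt .$$

For $t\le\frac1{32}$ we have $\Theta_t(A_0)=\Theta_t(0)$. Proposition 4.3, with $(0,A)$ in place of $(A,h)$, gives $\Theta_t(A)-\Theta_t(0)=O(t)$. So the right side is holomorphic for $-1<\operatorname{Re}s<98$. The first factor on the left is $1/s+O(1)$ near $0$. Therefore

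$$\log\frac{\det_\zeta(D_A^2+m^2)}{\det_\zeta(D_{A_0}^2+m^2)}=-2\int_0^\infty\big(\Theta_t(A)-\Theta_t(A_0)\big)\frac{dt}t .$$

We split this integral at $t=\ell$. It remains to compute the quadratic part, in which the constant part of $A$ plays no role by Lemma 4.1.

Put $\phi(u)=\Phi(t^2(u+m^2))$ and write $D_{gA}^2=P_0+gP_1+g^2|A|^2$, where $P_1=-2iA\cdot\nabla+\sigma\cdot\operatorname{curl}A$. In an eigenbasis of $P_0$, the coefficient of $g^2$ in $\operatorname{Tr}\phi(D_{gA}^2)$ is

$$\operatorname{Tr}\big(\phi'(P_0)|A|^2\big)+\frac12\sum_{n,n'}|(P_1)_{nn'}|^2\int_0^1\phi''\big(\theta\lambda_n+(1-\theta)\lambda_{n'}\big)d\theta .$$

By Lemma 4.1 we may compute on large covering tori, so momentum sums become integrals. Put $u_\theta=\theta(1-\theta)k^2$ and shift the momentum by a multiple of $k$. This gives $\int\rho_t^{(2)}dx=\sum_kq_t(k)|\hat A(k)|^2$, where

$$q_t(k)=2\int_0^1\!\!\int_{\mathbb R^3}\Big[\phi'(p^2)+\big(2p_1^2+\tfrac12k^2\big)\phi''(p^2+u_\theta)\Big]\frac{d^3p}{(2\pi)^3}d\theta .$$

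Integration by parts in $p_1$ turns $2p_1^2\phi''(p^2+u_\theta)$ into $-\phi'(p^2+u_\theta)$. Integration by parts in $\theta$ then turns $\phi'(p^2)-\phi'(p^2+u_\theta)$ into $-\frac12k^2(1-2\theta)^2\phi''(p^2+u_\theta)$. After a last integration by parts in $r=|p|$,

$$q_t(k)=-\frac{k^2}{\pi^2}\int_0^1\theta(1-\theta)\int_0^\infty\phi'(r^2+u_\theta)\,dr\,d\theta .$$

So (4.3) holds with

$$\Pi_\ell(k)=4\int_0^\ell q_t(k)\frac{dt}t=\frac{2k^2}{\pi^2}\int_0^1\theta(1-\theta)\int_0^\infty\frac{1-\Phi(\ell^2y)}y\,dr\,d\theta,\qquad y=r^2+u_\theta+m^2 .$$

With $m$ and $\Phi$ replaced by $0$, this equals $|k|/8$. Restoring $m$ lowers it by at most $m/\pi$. Restoring $\Phi$ lowers it by at most $C/\ell$, because $\Phi(\ell^2y)/y\le\Phi(\ell^2r^2)/u_\theta$. Finally, $0\le(1-\Phi(\ell^2y))/y\le C\min(\ell^2,r^{-2})$. These facts give (4.4). ∎

## 5. Proof of Theorem 1.

### 5.1. The Dirac operator in a Gaussian potential.

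Call a Fourier multiplier $\alpha$ *admissible* if $\alpha(-k)=\overline{\alpha(k)}$ and $|\alpha(k)|\le e/|k|$. We consider $A=a+\alpha\xi$, where $a\in[-\pi,\pi]^3$ is fixed or independent of $\xi$.

**Lemma 5.1.** *For every scale $\ell$, the pair of $A^\ell$ extends from rapidly decreasing $\alpha$ to all admissible $\alpha$. It is continuous in probability under pointwise convergence of $\alpha$, and*

$$\mathbb E\exp\big(c\,\ell^{-7/8}K_\ell(A)^2\big)\le2 .\tag{5.1}$$

*If $\ell/2<\varepsilon\le\ell$ and $|\alpha(k)|\le e|\hat\vartheta(\varepsilon k)|/|k|$, then (5.1) also holds with $\ell^2\|\nabla A\|_\infty$ in place of $K_\ell(A)$.*

The proof is in §7.2.

**Lemma 5.2.** *For every admissible $\alpha$ there is a random self-adjoint operator $D_A$ with compact resolvent, equal to the usual one when $\alpha$ decreases rapidly, with the following properties.*

1. *If $\alpha_n\to\alpha$ pointwise, then $D_{A_n}\to D_A$ in the norm resolvent sense, in probability.*
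2. *In that case $f(D_{A_n})\to f(D_A)$ in trace norm, in probability, for every continuous $f(\lambda)=O(|\lambda|^{-9})$. The convergence is uniform over equicontinuous families of $f$ with a common bound of this form.*
3. *If $\alpha$ never vanishes and $a$ is uniform, then $D_A$ is almost surely invertible.*

*Proof.* Pass to a subsequence along which the pairs converge almost surely at every scale. By (5.1) and Borel–Cantelli, almost surely $K_\ell(A)<\delta_0$ for all small $\ell$. Fix such an $\ell$.

Assume first that the $A_n$ are smooth. By Lemma 4.2, the resolvents $R_n=(D_{A_n}-i/\ell)^{-1}$ converge in norm to an injective operator $R$. The identities

$$R_n-R_n^*=\tfrac{2i}\ell R_nR_n^*=\tfrac{2i}\ell R_n^*R_n$$

pass to the limit. So $R$ is the resolvent of a self-adjoint operator, which we call $D_A$. Its resolvent is given by Lemma 4.2 in terms of the pair, so the convergence extends to all admissible $\alpha_n$. This proves (1).

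Moreover $R_n^4\to R^4$ in $\mathcal B(L^2,C^0)$, hence in Hilbert–Schmidt norm. Write $f(D)=R^4F(D)R^{*4}$, where $F=(\lambda^2+\ell^{-2})^4f$ vanishes at infinity. This proves (2).

For (3), split $\alpha\xi=W'+W''$ into the modes $|k|\le M$ and $|k|>M$. Smooth approximation shows that

$$D_A=D_{A_0+W''}+\sigma\cdot(a-A_0+W').$$

By (1), $D_{A_0+W''}$ is invertible with probability tending to one as $M\to\infty$. On this event, consider the Gohberg–Krein determinant

$$\det{}_8\big(1+D_{A_0+W''}^{-1}\,\sigma\cdot(a-A_0+W')\big).$$

It is an analytic function of the finitely many variables $(a,W')$, equal to $1$ at $(A_0,0)$. It vanishes exactly where $D_A$ is not invertible. Since $(a,W')$ has a density and is independent of $W''$, it is almost surely nonzero. ∎

### 5.2. Absorbing the quadratic term.

Let $\ell_0=2^{-j_0}\le\frac1{32}$ be a scale, to be chosen in §5.4. For $\varepsilon\ge0$ put

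$$w_\varepsilon(k)=\frac{k^2}{e^2}+N\Pi_{\ell_0}(k)|\hat\vartheta(\varepsilon k)|^2 .$$

By (4.4), **uniformly in $j_0$ and $\varepsilon$**,

$$k^2/e^2\le w_\varepsilon(k)\le w_*(k)\le Ck^2 .\tag{5.2}$$

The quadratic term in (4.3) changes $\mu$ into a constant multiple of $\mu_{w_\varepsilon}$. We realize all these measures on one probability space, by setting $W^\varepsilon=w_\varepsilon^{-1/2}\xi$. From now on $A_\varepsilon=a+\vartheta_\varepsilon*W^\varepsilon$. Its multiplier is admissible and converges pointwise to $w_0^{-1/2}$.

Define $J$ by $2^{-J-1}<\varepsilon\le2^{-J}$, and assume $J>j_0$. For $j_0\le j<J$ and a dyadic cube $Q$ of side $\ell=2^{-j}$, set

$$Y_{j,Q}=2N\int_{\ell/2}^\ell\int_Qr_t(x;A_\varepsilon)\,dx\,\frac{dt}t,\qquad \kappa_j=K_\ell(A_\varepsilon).$$

For $j=J$, integrate over all $t\in(0,\ell]$ instead, and set $\kappa_J=\ell^2\|\nabla A_\varepsilon\|_\infty$. Proposition 4.3 gives

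$$Y_{j,Q}\ge-C\kappa_j^2\quad\text{always},\qquad|Y_{j,Q}|\le C\kappa_j^4\quad\text{if }\kappa_j\le\delta.\tag{5.3}$$

For $j=J$, apply it with $(0,A_\varepsilon)$ in place of $(A,h)$. The scale $2^{-n}\ell$ then contributes $8^n(4^{-n}\kappa_J)^2$ to the first bound and $8^n(4^{-n}\kappa_J)^4$ to the second, and both series converge.

Set $Y^\flat_{j,Q}=\min(Y_{j,Q},1)$ and

$$X_j=\sum_Q\big(Y^\flat_{j,Q}-\mathbb EY^\flat_{j,Q}\big),\qquad T_j=\sum_Q\big(Y_{j,Q}-\mathbb EY^\flat_{j,Q}\big),$$

with $X_j=T_j=0$ for $j>J$. By Proposition 4.4,

$$\int\Psi\,d\nu_\varepsilon=\frac{\mathbb E[\Psi(a,W^\varepsilon)\mathcal D_\varepsilon]}{\mathbb E\mathcal D_\varepsilon},\qquad\mathcal D_\varepsilon=I_{\ell_0}(A_\varepsilon)^Ne^{-\sum_jT_j}\le e^{-\sum_jX_j}.\tag{5.4}$$

The constants $\mathbb EY^\flat_{j,Q}$ cancel in the quotient. They are the renormalization of the vacuum energy.

### 5.3. The estimate at one scale.

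**Proposition 5.3.** *With constants independent of $j_0$ and $\varepsilon$,*

$$\mathbb Ee^{pX_j}\le\exp\big(Cp^22^{-j/2}\big)\qquad\text{for }|p|\le c\,2^{7j/8}.$$

*In particular $\mathbb EX_j^2\le C2^{-j/2}$.*

*Proof.* **One cube.** By (5.3), $|Y^\flat_{j,Q}|\le C\min(\kappa_j^2,\kappa_j^4)$. Let $Z_Q=Y^\flat_{j,Q}-\mathbb EY^\flat_{j,Q}$. Lemma 5.1 gives $\mathbb EZ_Q^4\le C\ell^7$, and $\mathbb Ee^{2|pZ_Q|}\le C$ for $|p|\le c\ell^{-7/8}$. For such $p$,

$$\mathbb Ee^{pZ_Q}\le1+p^2\,\mathbb E\big[Z_Q^2e^{|pZ_Q|}\big]\le\exp\big(Cp^2\ell^{7/2}\big).\tag{5.5}$$

**Decoupling.** Let $Q^*$ be the open cube of side $8\ell$ concentric with $Q$. Let $\mathcal H_Q$ be the closed span of the variables $\langle W^\varepsilon,\gamma\rangle$, where $\gamma$ is the curl of a smooth field compactly supported in $Q^*$. Since $\varepsilon\le\ell$, Lemma 4.1 shows that $Z_Q$ is measurable with respect to $\mathcal H_Q$.

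Such a $\gamma$ is divergence free with mean zero. By (5.2), the variance of $\langle W^\varepsilon,\gamma\rangle$ is comparable to $\|\gamma\|^2_{\dot H^{-1}}$.

Take one such $\gamma_Q$ for each $Q$. Let $Q^{**}$ be the concentric cube of side $16\ell$. Choose $0\le\eta_Q\le1$ equal to $1$ on $Q^*$ and supported in $Q^{**}$, with $|\nabla\eta_Q|\le C/\ell$. For a smooth field $u$, let $u_Q$ be its mean on $Q^{**}$. By Poincaré's inequality and the bounded overlap of the cubes $Q^{**}$,

$$\Big|\sum_Q\langle\gamma_Q,u\rangle\Big|=\Big|\sum_Q\langle\gamma_Q,\eta_Q(u-u_Q)\rangle\Big|\le C\sum_Q\|\gamma_Q\|_{\dot H^{-1}}\|\nabla u\|_{L^2(Q^{**})}\le C\Big(\sum_Q\|\gamma_Q\|_{\dot H^{-1}}^2\Big)^{1/2}\|\nabla u\|_{L^2}.$$

By duality, the spaces $\mathcal H_Q$ satisfy the hypothesis of Lemma 2.1, with $C_0$ independent of $j,j_0,\varepsilon$. There are $\ell^{-3}$ cubes, so (5.5) yields

$$\mathbb Ee^{pX_j}\le\prod_Q\big(\mathbb Ee^{C_0pZ_Q}\big)^{1/C_0}\le\exp\big(Cp^2\ell^{1/2}\big).$$

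The variance bound follows by expanding at $p=0$. ∎

### 5.4. Summing over the scales.

**Stability.** Let $p_j=(1-2^{-1/4})^{-1}2^{(j-j_0)/4}$, so that $\sum_{j\ge j_0}1/p_j=1$. Fix $j_0$ so large that $2p_j\le c\,2^{7j/8}$ for all $j\ge j_0$. Hölder's inequality and Proposition 5.3 give

$$\mathbb Ee^{-2\sum_jX_j}\le\prod_j\big(\mathbb Ee^{-2p_jX_j}\big)^{1/p_j}\le\exp\Big(C\sum_jp_j2^{-j/2}\Big)\le C,\tag{5.6}$$

uniformly in $\varepsilon$.

**Convergence.** Fix $j$ and let $\varepsilon\to0$. Then $Y_{j,Q}$ converges in probability. For the term $\rho_t$ this is Lemma 5.2(2). For the term $\rho^{(2)}_t$ it follows from Lemma 5.1 and the last claim of Proposition 4.3. The variables $Y^\flat_{j,Q}$ are uniformly integrable, so their expectations converge too. Hence $T_j$ converges in probability.

By (5.3), $T_j=X_j$ as soon as $\kappa_j\le c$. By Lemma 5.1, this fails with probability at most $2\exp(-c2^{7j/8})$. Proposition 5.3 gives $\|\sum_{j\ge n}X_j\|_{L^2}\le C2^{-n/4}$. Therefore, uniformly in $\varepsilon$,

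$$\mathbb P\Big(\Big|\sum_{j\ge n}T_j\Big|>2^{-n/8}\Big)\le C2^{-n/4}.$$

It follows that $\sum_jT_j$ converges in probability to a finite random variable.

The factor $I_{\ell_0}(A_\varepsilon)$ is the Fredholm determinant of $H\big(\ell_0(D_{A_\varepsilon}^2+m^2)^{1/2}\big)$. By Lemma 5.2 it converges in probability, and its limit is almost surely positive. Thus $\mathcal D_\varepsilon\to\mathcal D$ in probability, with $0<\mathcal D<\infty$ almost surely. By (5.4) and (5.6), the convergence holds in $L^1$ and $\mathcal D\in L^2$.

### 5.5. End of the proof.

By Lemma 5.1 at the scale $\ell=1$, $W^\varepsilon\to W^0$ in probability in $\mathcal C^{-3/5}$, with uniform Gaussian tails. The field $W^0$ determines $\xi$, so $\mathcal D$ is a function of $(a,W^0)$. Hence $\nu_\varepsilon$ converges weakly to

$$d\nu=\frac{\mathcal D}{\mathbb E\mathcal D}\,d\mu_{w_0}.\tag{5.7}$$

For two mollifiers we may use the same $j_0$. The limits of $T_j$ and $I_{\ell_0}$ depend only on the limiting multiplier $w_0^{-1/2}$, so $\nu$ is the same for both. This proves (1). Claim (2) is Lemma 5.2 for the multipliers $\hat\vartheta(\varepsilon k)w_0^{-1/2}$.

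For (3), the singular values of $\mathbf D_A$ are the $\omega_n$, each repeated $2N$ times. So $I_{\ell_0}^N$ is the product of $H(\ell_0\omega)^{1/2}$ over these singular values. The norm of the exterior power $\Lambda^n\mathbf D_A^{-1}$ is the product of the $n$ largest values of $1/\omega$. Since $H(\ell_0\omega)^{1/2}\le\min(1,C\omega)$, we get

$$I_{\ell_0}(A_\varepsilon)^N\,\big|\det\big(\langle\varphi_i,\mathbf D_{A_\varepsilon}^{-1}\psi_j\rangle\big)\big|\le C^n\prod_i\|\varphi_i\|\|\psi_i\|,$$

even when $m=0$. By (5.6), the integrand of (2.1), written as in (5.4), is therefore bounded in $L^{3/2}$. By Lemma 5.2 it converges in probability. This proves (3) and completes the proof of Theorem 1. ∎

*Proof of Corollary 3.1.* The equality in (3.1) is the Cameron–Martin formula for $\mu$. The convergence is Theorem 1(3) with $n=0$. Holomorphy and the growth bound follow from (5.7), since $\mathcal D\in L^2$ and $w_0\ge k^2/e^2$. ∎

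## 6. Proof of Theorem 2.

By (5.7), $\nu$ is equivalent to $\mu_{w_0}$. By (4.4), $w_0/w_*-1=O(|k|^{-2})$, which is square summable in dimension three. On the other hand, $w_*/(k^2/e^2)-1=e^2N/(8|k|)$ is not square summable. Kakutani's theorem gives the first claim.

Now let $m>0$. We show that the far tails of $W$ are at least as heavy as under the Maxwell measure.

Fix a nonzero real trigonometric polynomial $h$, divergence free and of mean zero, and put $h_\varepsilon=\vartheta_\varepsilon*h$. Constants may now depend on $h$. For a small scale $\ell_*$, consider the event

$$\mathcal E=\big\{\|W^\varepsilon\|_{\mathcal C^{-3/5}}\le1/\ell_*\ \text{ and }\ K_\ell(A_\varepsilon)\le\ell^{2/5}\text{ for all scales }\ell\le\ell_*\big\}.$$

By (5.1) and (5.6), we can fix $\ell_*$ so that $\nu_\varepsilon(\mathcal E)\ge\frac12$ for all small $\varepsilon$.

For large $s$, choose a scale $\ell_1\le\ell_*$ comparable to $s^{-1/2}$ such that $\ell_1^{2/5}+s\ell_1^2\|\nabla h\|_\infty\le\delta$. On $\mathcal E$, we compare (4.3) at the scale $\ell_1$ for $A_\varepsilon+sh_\varepsilon$ and for $A_\varepsilon$.

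- By (4.4), the quadratic terms differ by at most $C\ell_1s^2\le Cs^{3/2}$.
- By (4.2), the remainders differ by at most
$$C\sum_{\ell\le\ell_1}\ell^{-3}(\ell^{2/5}+s\ell^2)^3s\ell^2\le C\sum_{\ell\le\ell_1}\big(s\ell^{1/5}+s^4\ell^5\big)\le Cs^{3/2}.$$
- For $t\ge\ell_1$ and $\omega\ge m$ we have $\chi(t\omega)\le C(1+tm)^{-1}\chi(\ell_1\omega)$. By Proposition 4.3, $\Theta_{\ell_1}(A_\varepsilon+sh_\varepsilon)\le C\ell_1^{-3}$. Hence $-\log I_{\ell_1}(A_\varepsilon+sh_\varepsilon)\le Cs^{3/2}\log s$, while $I_{\ell_1}(A_\varepsilon)\le1$.

So on $\mathcal E$, the ratio of the two determinants is at least $\exp(-Cs^{3/2}\log s)$. Integrating its $N$-th power against $\nu_\varepsilon$ gives

$$Z_\varepsilon(sh)/Z_\varepsilon\ge\tfrac12\exp(-Cs^{3/2}\log s).$$

By (3.1), for large $s$,

$$\log\int e^{s\langle W,h\rangle_e}d\nu\ge\tfrac12s^2\langle h,h\rangle_e-Cs^{3/2}\log s .$$

Suppose that $W$ were Gaussian under $\nu$, with covariance $\Gamma$. The last inequality would force each real Fourier mode of $W$ to have variance at least $e^2/k^2$. The corresponding diagonal entries of $w_*^{1/2}\Gamma w_*^{1/2}-1$ would then be at least $e^2N/(8|k|)$, so this operator would not be Hilbert–Schmidt. By the Feldman–Hájek theorem, this contradicts the equivalence of $\nu$ and $\mu_*$. ∎

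## 7. Appendix.

### 7.1. Proof of Lemma 4.2.

The multiplier $G$ has symbol $(\sigma\cdot q+i)/(1+q^2)$ and maps $B_p^s$ to $B_p^{s+1}$. Put $U=-GV\in\mathcal C^{2/5}$. We first check that

$$E(V,u)=G(V\succ u)-(GV)\succ u$$

is bounded from $\mathcal C^{-3/5}\times B_p^{2/5}$ to $B_p^{4/5}$.

Let $u_i=\sum_{j<i-1}\Delta_ju$. The $i$-th term of $E$ is $G(\Delta_iV\,u_i)-(G\Delta_iV)u_i$, and it has frequencies of order $2^i$. On these frequencies, $G$ is convolution with a kernel whose first absolute moment is $O(2^{-2i})$. The $L^p$ norm of this term is therefore at most

$$C2^{-2i}\|\Delta_iV\|_\infty\|\nabla u_i\|_p\le C2^{-4i/5}\|V\|_{\mathcal C^{-3/5}}\|u\|_{B_p^{2/5}},$$

as required.

For $f\in L^p$, consider the linear system for $(u,u^\sharp)\in B_p^{2/5}\times B_p^{4/5}$:

$$\begin{aligned}u&=U\succ u+u^\sharp,\\ u^\sharp&=Gf-G\big(V\prec u+\mathbb Vu+\operatorname{Com}(V,U,u)+V\circ u^\sharp\big)-E(V,u).\end{aligned}$$

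By §2.2, all the terms in the parentheses lie in $B_p^{-1/5}$.

Give the product space the norm $\|u\|+C_1\|u^\sharp\|$, with $C_1$ a large constant. For a pair of size less than $\delta_0$, the linear part of the right side then has norm at most $\frac12+C\delta_0$. It is also a polynomial in $(V,\mathbb V)$. For small $\delta_0$, the Neumann series defines a bounded holomorphic family

$$R:L^p\to B_p^{2/5},\qquad Rf=u,$$

given by the same formula for $p=2,\frac83,4,8$.

Since $\frac38<\frac25$, the Besov embeddings show that $R$ maps $L^2\to L^{8/3}\to L^4\to L^8\to C^0$. This gives the claim on $R^4$.

If $u=0$, then $u^\sharp=0$ and $Gf=0$, so $R$ is injective. For the pair of a smooth $A$, we have $\mathbb V=V\circ U$. The system then sums to $u=Gf-G(Vu)$, which is $(D_A-i)u=f$. ∎

### 7.2. Proof of Lemma 5.1.

The constant $\ell a$ is a bounded perturbation of size $O(\ell)$, and its cross terms in $\mathbb V$ are continuous in $V$. We may therefore take $a=0$.

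The Fourier modes $q=\ell k$ of $A^\ell$ have covariance matrices $\Sigma(q)$ that are real, symmetric, even in $q$, and bounded by $C\ell L^{-3}|q|^{-2}$. Uniformly in $L$, we have $L^{-3}\sum_{0<|q|\le2^i}|q|^{-2}\le C2^i$. Hence

$$\mathbb E|\Delta_iV(y)|^2\le C\ell\,2^i .$$

For rapidly decreasing $\alpha$, the field $\mathbb V$ is the sum of its mean and an element of the second Wiener chaos. The mean is

$$-\sum_q\sum_{n,n'}\Sigma_{nn'}(q)\,\sigma_n\frac{\sigma\cdot q+i}{1+q^2}\sigma_{n'}=-i\sum_q\frac{\operatorname{tr}\Sigma(q)}{1+q^2}.$$

The term containing $\sigma\cdot q$ cancels because it is odd in $q$. This is why the Dirac operator needs no counterterm. The last sum converges absolutely for every admissible $\alpha$ and is $O(\ell)$. We take it as the definition of the mean in general.

For the chaos part, Wick's theorem gives

$$\mathbb E|\Delta_i(\mathbb V-\mathbb E\mathbb V)(y)|^2\le C\ell^2L^{-6}\sum_{q,q'}\frac1{|q|^2|q'|^2(1+|q'|^2)} .$$

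The sum runs over pairs with $|q+q'|\le C2^i$ such that $1+|q|$ and $1+|q'|$ are comparable and at least $c2^i$. Pairs with bounded $q$ contribute $O(\ell^2)$. Pairs with $|q|$ of order $2^n\gg1$ contribute $O(\ell^22^{3i-3n})$. The total is $O(\ell^2)$.

Gaussian hypercontractivity converts these variances into $p$-th moments. For $p\ge60$ we use the embeddings $B_{p,p}^{-11/20}\subset\mathcal C^{-3/5}$ and $B_{p,p}^{-1/10}\subset\mathcal C^{-1/5}$. Integration over $\mathbb T_L$ costs a factor $L^3$, so

$$\big\|\,\|V\|_{\mathcal C^{-3/5}}\big\|_{L^p(\mathbb P)}\le C(p\ell)^{1/2}L^{3/p},\qquad\big\|\,\|\mathbb V\|_{\mathcal C^{-1/5}}\big\|_{L^p(\mathbb P)}\le Cp\ell L^{3/p}.$$

Thus $\|K_\ell(A)^2\|_{L^p(\mathbb P)}\le Cp\,\ell^{7/8}$ for all $p\ge1$, which gives (5.1). The same estimates applied to differences, together with dominated convergence, give the extension to all admissible $\alpha$ and its continuity.

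For the last claim, the Gaussian field $\ell^2(\nabla A)(\ell y)$ and its gradient have pointwise variance at most

$$C\ell^4\sum_k(1+\ell^2k^2)|\hat\vartheta(\varepsilon k)|^2\le C\ell .$$

We conclude in the same way, using the embedding $W^{1,p}(\mathbb T_L)\subset L^\infty$. ∎
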